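\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb{E}}
\newcommand{\U}{\mathrm{U}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\Or}{\mathrm{O}}
\newcommand{\USp}{\mathrm{USp}}
\newcommand{\kk}{\mathfrak{k}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}

\begin{document}

\title[Unitary $t$-groups without the classification]{The sharp bound for unitary $t$-groups without the classification of finite simple groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
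A finite subgroup of $\U(n)$ is called a unitary $t$-group if it is a unitary $t$-design, that is, if the $2t$-th absolute moment of its trace equals that of $\U(n)$.
For $n\ge2$ the number $t$ is known to be bounded independently of $n$, by the work of Guralnick--Tiep (2005) on Larsen's conjecture.
That work depends on the classification of finite simple groups.

We prove the sharp bound $t\le5$ without the classification.
More precisely, a closed subgroup of $\U(n)$ with the same twelfth moment as $\U(n)$ contains $\SU(n)$.
We prove the corresponding statement for orthogonal and symplectic groups of degree at least $20$, using the twentieth moment.
The method also applies to integral fusion categories, for which no classification is available.
It shows that a finite depth subfactor of integer index is at most $5$-supertransitive, and this bound is again sharp.
\end{abstract}

\maketitle

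\noindent
Keywords: unitary design, unitary $t$-group, Larsen's conjecture, linear programming, totally positive algebraic integer, fusion category, supertransitivity

\section{Introduction and $t$-groups in compact classical groups}
\label{sec:intro}

\noindent
Let $V=\mathbb{C}^n$, and let $K$ be the unitary group $\U(n)$, the orthogonal group $\Or(n)$, or, for even $n$, the compact symplectic group $\USp(n)$ acting on $V$.
For a closed subgroup $G\subseteq K$ with Haar probability measure $dg$, put
\[
m_k(G)=\int_G|\tr g|^{2k}\,dg=\dim\End_G(V^{\otimes k}).
\]
This number is the \textit{$2k$-th moment} of $G$.
Clearly $m_k(G)\ge m_k(K)$.

\begin{definition}[$t$-groups]
A closed subg $G\subseteq K$ is a \textit{$t$-group in $K$} if $m_t(G)=m_t(K)$.
\end{definition}

A finite subgroup of $\U(n)$ is a $t$-group exactly when it is a unitary $t$-design; see Gross--Audenaert--Eisert \cite{GAE} (2007).
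The same condition is used in number theory to identify monodromy groups from their moments; see Katz \cite{Katz} (2004).

Guralnick--Tiep \cite{GT} (2005) settled Larsen's eighth moment conjecture.
They showed that for $n\ge5$ there is no finite $4$-group in $K$, except for $2.J_2\subset\USp(6)$.
Bannai--Navarro--Rizo--Tiep \cite{BNRT} (2020) completed the description of the finite unitary $t$-groups with $t\ge2$.
It follows from these papers that $t\le5$ for every finite $t$-group in $\U(n)$, $n\ge2$.

Both papers rest on the classification of finite simple groups (CFSG).
Jordan's theorem bounds $t$ without CFSG, but only in terms of $n$.
To our knowledge, no bound independent of $n$ has been proved without CFSG.
We solve this problem for all three families, and in the unitary case we obtain the best possible constant.

Section~\ref{sec:LP} gives two inequalities for the masses that a Galois invariant measure places at $0$ and $1$.
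Section~\ref{sec:galois} attaches such a measure to a $t$-group.
Section~\ref{sec:unitary} proves the main result, Theorem~\ref{thm:unitary}: every $6$-group in $\U(n)$ contains $\SU(n)$.
Section~\ref{sec:real} treats the orthogonal and symplectic groups.
The statements of these two sections were known with CFSG, and what is new there is the independence from it.
The statements of Section~\ref{sec:fusion}, on fusion categories and subfactors, are to our knowledge new.
Section~\ref{sec:remarks} explains the limits of the method.

The ingredients are (i) the linear programming method of design theory, as in Delsarte--Goethals--Seidel \cite{DGS} (1977), (ii) Siegel's bound for the trace of a totally positive algebraic integer, applied to characters as Thompson did, and (iii) the orthogonality of distinct Galois conjugates of a character.
Every numerical step can be checked by hand.

\section{Linear programming method for measures on algebraic integers}
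\label{sec:LP}

\begin{definition}[Arithmetic measures]
A finitely supported probability measure on $[0,\infty)$ is \textit{arithmetic} if its support consists of algebraic integers and it gives equal mass to algebraic conjugates.
\end{definition}

Thus every non-zero point of the support is totally positive.
We write $y$ for a random variable with this distribution, $\E$ for expectation, and $w_0$, $w_1$ for the probabilities of $y=0$ and $y=1$.

Siegel (1945) proved the following.

\begin{theorem}[\cite{Siegel}]\label{thm:siegel}
A totally positive algebraic integer $\alpha\ne1$ of degree $d$ has trace at least $3d/2$.
\end{theorem}

Thompson deduced that an irreducible character is zero or a root of unity on more than a third of the group; see \cite[Problem 3.15]{Isaacs}.
The next lemma is his argument.

\begin{lemma}\label{lem:thompson}
If $y$ has an arithmetic distribution and $\E y=1$, then
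\begin{equation}\label{eq:three}
3w_0+w_1\ge1 .
\end{equation}
If moreover every value of $y$ has degree $1$ or $3$, then
\begin{equation}\label{eq:cubic}
\tfrac52w_0+w_1\ge1 .
\end{equation}
\end{lemma}

\begin{proof}
By Theorem~\ref{thm:siegel}, every Galois orbit in the support, other than $\{0\}$ and $\{1\}$, has mean at least $3/2$.
Hence $1\ge w_1+\frac32(1-w_0-w_1)$, which is \eqref{eq:three}.
Since traces are integers, such an orbit of size $1$ or $3$ has mean at least $5/3$.
This gives \eqref{eq:cubic}.
\end{proof}

Upper bounds for the two masses come from test functions.
Let $F$ be a real random variable which equals $A$ when $y=0$ and equals $B$ when $y=1$.
Then
\begin{equation}\label{eq:LP}
A^2w_0+B^2w_1\le\E F^2 .
\end{equation}
This is the usual source of Fisher type inequalities.
We do not require $F$ to be a polynomial in $y$, and this freedom will be needed later.

We shall use the Laguerre polynomials $L_j$, which are orthonormal for $e^{-y}dy$ on $[0,\infty)$.
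The moments of this measure are $k!$.
We have
\[
L_0=1,\quad L_1=1-y,\quad L_2=1-2y+\tfrac12y^2,\quad L_3=1-3y+\tfrac32y^2-\tfrac16y^3 .
\]
Also $L_j(0)=1$, and $L_j(1)=1,\,0,\,-\frac12,\,-\frac23,\,-\frac58$ for $j=0,\dots,4$.

\begin{proposition}\label{prop:measures}
Suppose that $y$ has an arithmetic distribution.
\begin{enumerate}
\item The moments $\E y^k$, $1\le k\le6$, cannot be the Catalan numbers $1,2,5,14,42,132$.
\item The equality $\E y^k=k!$ cannot hold for all $k\le8$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) If the moments were as stated, the polynomials
\[
u_0=1,\quad u_1=y-1,\quad u_2=y^2-3y+1,\quad u_3=y^3-5y^2+6y-1
\]
would be orthonormal.
Take $F=u_0-2u_1+3u_2-3u_3$.
Then $F(0)=9$, $F(1)=-5$ and $\E F^2=23$.
By \eqref{eq:LP} and \eqref{eq:three}, $23\ge81w_0+25w_1\ge25$, a contradiction.

(2) Suppose it holds, and take $F=-L_0+3L_1+5L_2+6L_3+5L_4$.
Then $F(0)=18$, $F(1)=-85/8$ and $\E F^2=96$.
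Since $18^2=3\cdot108$ and $(85/8)^2>108$, we obtain $96\ge108(3w_0+w_1)\ge108$, a contradiction.
\end{proof}

\section{Galois conjugates of the character of a $t$-group}
\label{sec:galois}

\noindent
In this section $K=\U(n)$ with $n\ge2$, or $K=\Or(n)$, $\USp(n)$ with $n\ge20$.
Put $E=V\otimes V^*$.
Its character is $y(g)=|\tr g|^2$.
Let $\kk$ be the complexification of the derived algebra of $\operatorname{Lie}K$.
It is a simple Lie algebra and an irreducible $K$-submodule of $E$.

The following lemma is standard.
Its last part is Larsen's alternative \cite{Katz}.

\begin{lemma}\label{lem:larsen}
Let $G$ be a $t$-group in $K$, with $t\ge2$.
\begin{enumerate}
\item We have $m_k(G)=m_k(K)$ for all $k\le t$.
\item If $2j\le t$, every irreducible $K$-submodule of $E^{\otimes j}$ is irreducible under $G$.
\item Either $G$ contains $[K^\circ,K^\circ]$, or $G$ is finite modulo scalars.
\end{enumerate}
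\end{lemma}

\begin{proof}
The number $m_k(G)$ is the dimension of the space of $G$-invariants in $E^{\otimes k}$.
Since $E$ contains the trivial module, $E^{\otimes k}$ is a direct summand of $E^{\otimes t}$ for $k\le t$.
So $G$ and $K$ have the same invariants in $E^{\otimes k}$, which proves (1).
Taking $k=2j$ gives $\End_G(E^{\otimes j})=\End_K(E^{\otimes j})$, which proves (2).

The complexified Lie algebra of $G$ modulo scalars is a $G$-submodule of $\kk$.
By (2) it is $0$ or $\kk$.
In the first case $G$ is finite modulo scalars.
In the second, $\operatorname{Lie}G$ and $\operatorname{Lie}K$ have the same derived algebra.
\end{proof}

Suppose now that the quotient $\Gamma$ of $G$ by its scalars is finite.
Then $y$ is a character of $\Gamma$, and we regard it as a random variable on $\Gamma$ with the uniform measure.
For each Galois automorphism $\sigma$ there is an integer $a$ prime to $|\Gamma|$ such that $\sigma(y(g))=y(g^a)$ for all $g$.
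Since $g\mapsto g^a$ is a bijection, the distribution of $y$ is arithmetic.

Let
\[
y_1=y,\ y_2,\ \dots,\ y_r
\]
be the distinct Galois conjugates of the character $y$.
We record three observations.
\begin{enumerate}
\item[(G1)] All the $y_i$ have the same distribution. They all equal $0$ where $y=0$, and they all equal $1$ where $y=1$.
\item[(G2)] The values of $y$ generate a Galois extension of $\mathbb{Q}$ of degree $r$. So the degree of each value divides $r$.
\item[(G3)] The Galois group permutes the $y_i$ transitively and fixes the integers $\E\,y_i^ay_j^b$.
\end{enumerate}

For $r=2$ we need a substitute for Lemma~\ref{lem:thompson}.
Write $m_k=\E y^k$.

\begin{lemma}\label{lem:quadratic}
Suppose that $r=2$, $m_1=1$, $m_2>1$, $\E\,y_1y_2=1$ and $\E\,y_1^2y_2=m_2$.
Then
\[
w_0\ge\frac{(m_2-1)^2}{m_3-1}.
\]
\end{lemma}

\begin{proof}
The functions $T=y_1+y_2$ and $N=y_1y_2$ take rational integer values.
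Where $y\ne0$ we have $1\le N\le T^2/4$, and hence $T\ge2$.
For $b>0$ put
\[
Q=(T-2)(T-b+1)^2+(4b-2-3T)(N-1).
\]
This is affine in $N$.
It equals $(T-2)(T-b+1)^2$ at $N=1$, and $\frac14(T-2)(T-2b)^2$ at $N=T^2/4$.
Therefore $Q\ge0$ where $y\ne0$.
Where $y=0$ we have $Q=-2b^2$.
So $\E Q\ge-2b^2w_0$.

By the hypotheses and (G3),
\[
\E T=2,\quad \E T^2=2m_2+2,\quad \E T^3=2m_3+6m_2,\quad \E N=1,\quad \E NT=2m_2 .
\]
Substitution gives $\E Q=2(m_3-1)-4b(m_2-1)$.
Now take $b=(m_3-1)/(m_2-1)$.
\end{proof}

\section{The non-existence of finite unitary $6$-groups}
\label{sec:unitary}

\begin{theorem}\label{thm:unitary}
Let $n\ge2$.
If $G$ is a closed subgroup of $\U(n)$ with $m_6(G)=m_6(\U(n))$, then $G$ contains $\SU(n)$.
\end{theorem}

\begin{corollary}
If a finite subgroup of $\U(n)$, $n\ge2$, is a unitary $t$-design, then $t\le5$.
This bound is attained.
\end{corollary}

\begin{proof}
The bound follows from Theorem~\ref{thm:unitary} and Lemma~\ref{lem:larsen}(1).
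The binary icosahedral group is irreducible on $\operatorname{Sym}^k\mathbb{C}^2$ for $k\le5$, so it is a $5$-group in $\U(2)$.
\end{proof}

For the rest of the section, suppose that $G$ is a counterexample to Theorem~\ref{thm:unitary}.
By Lemma~\ref{lem:larsen} it is finite modulo scalars, and the notation of Section~\ref{sec:galois} applies.

\subsection{The moments}
By Schur--Weyl duality, $m_k(\U(n))$ is the sum of the squared degrees of the irreducible characters of $S_k$ whose partitions have at most $n$ rows.
For $n=2$ these are the Catalan numbers, which Proposition~\ref{prop:measures}(1) excludes.
Hence $n\ge3$.

Write $m_k=k!-\delta_k$.
Then $\delta_k=0$ for $k\le3$, and the other values are as follows.
\[
\begin{array}{c|cccc}
 & n=3 & n=4 & n=5 & n\ge6\\ \hline
\delta_4 & 1 & 0 & 0 & 0\\
\delta_5 & 17 & 1 & 0 & 0\\
\delta_6 & 207 & 26 & 1 & 0
\end{array}
\]
For a real cubic $q=ay^3+by^2+cy+e$ we therefore have
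\begin{equation}\label{eq:Delta}
\E\,q(y)^2=\int_0^\infty q(y)^2e^{-y}dy-\Delta(q),
\end{equation}
where
\[
\Delta(q)=\delta_6a^2+2\delta_5ab+\delta_4(b^2+2ac).
\]

\subsection{The mixed moments}

\begin{lemma}\label{lem:mixedU}
If $i\ne j$ and $\deg q\le3$, then $\E\,q(y_i)(1-y_j)=0$.
\end{lemma}

\begin{proof}
By (G3) we may assume $i=1$.
The character $y-1$ of $\kk$ is irreducible on $G$.
So $y_j-1$ is an irreducible character of degree $n^2-1$, different from $y-1$.
The function $q(y)$ is a linear combination of characters of irreducible $\U(n)$-submodules of $E^{\otimes3}$.
These are irreducible under $G$ by Lemma~\ref{lem:larsen}(2).
It suffices to show that none of them has dimension $n^2-1$ unless it is isomorphic to $\kk$.

A non-trivial one has as its highest weight a non-zero dominant element $\lambda$ of the root lattice.
Then $\lambda$ dominates the highest root.
So the weights of the module include $0$ and all $n(n-1)$ roots.
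If $\lambda$ is not the highest root, its Weyl orbit supplies at least $n$ further weights, and the dimension exceeds $n^2$.
\end{proof}

Since $\E(1-y_j)^2=1$, the lemma shows that for $\deg q\le3$ and real $s$,
\begin{equation}\label{eq:norm}
F=q(y)+s\sum_{j=2}^r(1-y_j)\quad\text{satisfies}\quad \E F^2=\E\,q(y)^2+(r-1)s^2 .
\end{equation}
By (G1), inequality \eqref{eq:LP} applies to $F$ with $A=q(0)+(r-1)s$ and $B=q(1)$.

\subsection{Proof of Theorem~\ref{thm:unitary}}
We distinguish three cases according to $r$.

\medskip
\noindent\textbf{Case (1)}: $r=1$.
Then $y$ takes rational integer values.
The polynomial
\begin{align*}
P(y)&=y(y-1)(y-3)(y-4)(y-7)(y-8)\\
&=y^6-23y^5+195y^4-745y^3+1244y^2-672y
\end{align*}
is non-negative at every integer.
However,
\[
\E P(y)=-14-\delta_6+23\delta_5-195\delta_4 .
\]
This equals $-25$, $-17$, $-15$ for $n=3,4,5$, and $-14$ for $n\ge6$, a contradiction.

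\medskip
\noindent\textbf{Case (2)}: $r=2$.
By Lemma~\ref{lem:mixedU}, Lemma~\ref{lem:quadratic} applies with $m_2=2$ and $m_3=6$.
It gives $w_0\ge1/5$.
In \eqref{eq:norm} take $s=1$ and
\[
q=L_0+L_1+L_2+L_3=-\tfrac16y^3+2y^2-6y+4 .
\]
For $n=3,4,5$ we have $36\Delta(q)=15,2,1$.
So $\E F^2\le5$ for every $n\ge3$, by \eqref{eq:Delta}.
Here $A=5$ and $B=-1/6$, and hence
\[
25w_0+\tfrac1{36}w_1\le5 .
\]
It follows that $w_0=1/5$ and $w_1=0$, contrary to \eqref{eq:three}.

\medskip
\noindent\textbf{Case (3)}: $r\ge3$.
For $\kappa>0$ take $s=\kappa/r$ and
\[
q=-6L_0+sL_1+10L_2+12L_3=-2y^3+23y^2-(56+s)y+16+s .
\]
For $n=3,4,5$ we have $\Delta(q)=17+4s,\,12,\,4$.
So $\E F^2\le280+rs^2$ for every $n\ge3$.
Here $A=16+\kappa$ and $B=-19$, and hence
\[
(16+\kappa)^2w_0+361w_1\le280+\kappa^2/r .
\]
If $r=3$, take $\kappa=15$.
We get $961w_0+361w_1\le355$, whereas the left side is at least $361$ by (G2) and \eqref{eq:cubic}.
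If $r\ge4$, take $\kappa=17$.
We get $1089w_0+361w_1<353$, whereas the left side is at least $361$ by \eqref{eq:three}.
This completes the proof. \qed

\section{The non-existence of finite orthogonal and symplectic $10$-groups}
\label{sec:real}

\begin{theorem}\label{thm:real}
Let $K=\Or(n)$ or $\USp(n)$ with $n\ge20$.
If $G$ is a closed subgroup of $K$ with $m_{10}(G)=m_{10}(K)$, then $G$ contains $K^\circ$.
\end{theorem}

\begin{corollary}
There is an absolute constant $t_0$ such that $t\le t_0$ for every finite $t$-group in $\U(n)$, $\Or(n)$ or $\USp(n)$, apart from $\U(1)$, $\Or(1)$ and $\Or(2)$.
\end{corollary}

\begin{proof}
Theorems~\ref{thm:unitary} and \ref{thm:real} leave finitely many groups $K$.
For each of them, Jordan's theorem gives a number $J$ such that every finite subgroup has an abelian subgroup of index at most $J$.
All irreducible representations of such a finite subgroup have degree at most $J$.
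Since $K^\circ$ is not abelian, some $E^{\otimes j}$ has an irreducible $K$-submodule of larger dimension.
The proof of Lemma~\ref{lem:larsen}(2) is valid for every $n$, and gives $t<2j$.
\end{proof}

Suppose that $G$ is a counterexample to Theorem~\ref{thm:real}.
It is finite by Lemma~\ref{lem:larsen}.
By classical invariant theory \cite{Weyl}, we have $m_k=(2k-1)!!$ for $k\le10$.
These are the moments of the square of a standard real Gaussian variable.

\subsection{The mixed moments}

\begin{lemma}\label{lem:mixedO}
If $i\ne j$, $a\le2$ and $b\le5$, then $\E\,y_i^ay_j^b=m_am_b$.
\end{lemma}

\begin{proof}
Write $E=\mathbb{C}\oplus\kk\oplus S$.
The $K$-modules $\kk$ and $S$ are irreducible, and their dimensions are different and at most $n(n+1)/2$.
The traceless part of the anticommutator maps $\kk\otimes\kk$ onto $S$.

Every irreducible $K$-submodule of $E^{\otimes4}$ not isomorphic to $\mathbb{C}$, $\kk$ or $S$ has as its highest weight a partition of $4$, $6$ or $8$.
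It therefore has the weight $(1,1,1,1,0,\dots,0)$.
The Weyl orbit of this weight has $16\binom{\lfloor n/2\rfloor}{4}>n(n+1)/2$ elements.
By Lemma~\ref{lem:larsen}(2), it follows that $\kk$ and $S$ are determined by their dimensions among the irreducible $G$-submodules of $E^{\otimes4}$.

By (G3) we may assume $i=1$.
Let $V'$ be a Galois conjugate of the $G$-module $V$ which gives rise to $y_j$.
It is irreducible and has the same Frobenius--Schur indicator and the same moments as $V$.
So it defines a second embedding of $G$ as a $10$-group in $K$.
Let $E'$, $\kk'$, $S'$ be the resulting $G$-modules.

We have $\E\,y_1^ay_j^b=\dim\Hom_G(E^{\otimes a},E'^{\otimes b})$, and the trivial constituents contribute $m_am_b$.
Suppose that the two modules have a non-trivial irreducible constituent $W$ in common.
By Lemma~\ref{lem:larsen}(2) for the second embedding, $W$ extends to a non-trivial irreducible $K$-submodule of $V^{\otimes2b}$.
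The Lie algebra acts non-trivially on this module, since the determinant character of $\Or(n)$ does not occur in $V^{\otimes2b}$ for $2b<n$.
As $\kk$ is simple, we obtain embeddings of $G$-modules
\[
\kk'\subseteq\End W\subseteq E^{\otimes2a}\subseteq E^{\otimes4}.
\]
Hence $\kk'\cong\kk$.
Then $S'$ occurs in $\kk'\otimes\kk'\cong\kk\otimes\kk\subseteq E^{\otimes4}$, and so $S'\cong S$.
Thus $E'\cong E$, contrary to $y_j\ne y_1$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:real}}
Let $H_k$ be the Hermite polynomials given by $H_0=1$, $H_1=x$ and $H_{k+1}=xH_k-kH_{k-1}$.
For $k=0,\dots,11$ the values $H_k(1)$ are
\[
1,\ 1,\ 0,\ -2,\ -2,\ 6,\ 16,\ -20,\ -132,\ 28,\ 1216,\ 936 .
\]
Define polynomials $e_k$ by $e_k(x^2)=H_{2k}(x)/\sqrt{(2k)!}$.
By Lemma~\ref{lem:mixedO}, the functions
\[
e_0(y),\dots,e_5(y),\qquad e_1(y_j),\ e_2(y_j)\quad(2\le j\le r)
\]
are orthonormal.
Since $e_k(0)^2=4^{-k}\binom{2k}{k}$, we have
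\[
\sum_{k=0}^5e_k(0)^2=\frac{693}{256},\qquad e_1(0)^2+e_2(0)^2=\frac78 .
\]
The values of $H_k(1)$ give
\[
\sum_{k=0}^5e_k(1)^2>\frac73,\qquad e_1(1)^2+e_2(1)^2=\frac16 .
\]
Bessel's inequality for the indicator functions of $y=0$ and $y=1$, together with (G1), now yields
\begin{equation}\label{eq:masses}
w_0\le\frac{256}{469+224r},\qquad w_1\le\frac{6}{r+13}.
\end{equation}

\medskip
\noindent\textbf{Case (1)}: $r=1$.
Let $x_1<\dots<x_5$ be the positive zeros of $H_{11}$.
Since $H_{11}(0)=0$, $H_{11}'(0)=-10395$ and $H_{11}(1)=936$, we have $x_1<1$.
Put
\[
P(y)=y(y-1)\prod_{i=2}^5(y-x_i^2)^2 .
\]
As $y$ takes integer values, $\E P(y)\ge0$.
On the other hand, $\E P(y)$ is the Gaussian integral of $P(x^2)$, a polynomial of degree $20$.
The Gauss--Hermite formula with $11$ nodes computes this integral exactly and has positive weights.
Only the nodes $\pm x_1$ contribute, and $P(x_1^2)<0$.
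This is a contradiction.

\medskip
\noindent\textbf{Case (2)}: $r=2$.
By Lemma~\ref{lem:mixedO}, Lemma~\ref{lem:quadratic} applies with $m_2=3$ and $m_3=15$.
It gives $w_0\ge2/7$.
But \eqref{eq:masses} gives $w_0\le256/917<2/7$.

\medskip
\noindent\textbf{Case (3)}: $r\ge3$.
If $r=3$, then \eqref{eq:masses} gives $w_0<1/4$ and $w_1\le3/8$, contrary to \eqref{eq:cubic}.
If $r\ge4$, it gives $w_0<1/5$ and $w_1<2/5$, contrary to \eqref{eq:three}. \qed

\section{Integral fusion categories and subfactors of integer index}
\label{sec:fusion}

\noindent
A fusion category $\mathcal{C}$ over $\mathbb{C}$ is \textit{integral} if all its objects have integer Frobenius--Perron dimension.
The representations of a semisimple Hopf algebra form an example.
Let $R$ be the Grothendieck ring of $\mathcal{C}$, and let $\tau(X)=\dim\Hom(\mathbf{1},X)$.
The algebra $R\otimes\mathbb{C}$ is semisimple, and
\begin{equation}\label{eq:codegree}
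\tau=\sum_{\rho}f_\rho^{-1}\tr_\rho ,
\end{equation}
where $\rho$ runs over its irreducible representations.
The positive numbers $f_\rho$ are the \textit{formal codegrees}.
Ostrik (2015) gave them the following meaning.

\begin{theorem}[{\cite[Theorem 2.13]{Ostrik}}]\label{thm:ostrik}
If $\mathcal{C}$ is a spherical fusion category, then each $\dim(\mathcal{C})/f_\rho$ is the dimension of a simple object of the Drinfeld center of $\mathcal{C}$.
\end{theorem}

\begin{lemma}\label{lem:fusion}
Let $\mathcal{C}$ be integral.
Let $Y$ be an object whose multiplication matrix on $R$ is positive semidefinite.
Then the numbers $\tau(Y^{\otimes k})$ are the moments of an arithmetic measure.
\end{lemma}

\begin{proof}
By Etingof--Nikshych--Ostrik \cite[Propositions 8.23 and 8.24]{ENO} (2005), $\mathcal{C}$ has a spherical structure whose dimensions are the Frobenius--Perron dimensions.
Then $\dim(\mathcal{C})$ and the dimensions of all objects of the center are integers.
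By Theorem~\ref{thm:ostrik}, every $f_\rho$ is rational.

Apply a Galois automorphism to \eqref{eq:codegree}, evaluated on $R$.
Since the characters $\tr_\rho$ are linearly independent, conjugate representations have equal formal codegrees.
Give mass $f_\rho^{-1}$ to each eigenvalue of $\rho(Y)$, counted with multiplicity, and sum over $\rho$.
The resulting measure is Galois invariant and has the required moments.
Its support consists of eigenvalues of a positive semidefinite integer matrix.
\end{proof}

The lemma applies to $Y=X\otimes X^*$.
So Proposition~\ref{prop:measures} gives the following.

\begin{theorem}
Let $X$ be an object of an integral fusion category, and put $a_k=\dim\Hom(\mathbf{1},(X\otimes X^*)^{\otimes k})$.
Then $a_k\ne k!$ for some $k\le8$, and $a_k\ne\frac1{k+1}\binom{2k}{k}$ for some $k\le6$.
\end{theorem}

We call a subfactor \textit{$t$-supertransitive} if its principal graph, up to depth $t$, is a path with $t$ edges starting at the distinguished vertex.
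It is a well-known problem whether $t$ is bounded for finite depth subfactors of index greater than $4$; see Jones--Morrison--Snyder \cite{JMS} (2014).
For integer index we have the following answer.

\begin{theorem}\label{thm:subfactor}
A finite depth subfactor $N\subset M$ of integer index is not $6$-supertransitive.
\end{theorem}

\begin{proof}
Let $\mathcal{C}$ be the fusion category generated by the $N$--$N$ bimodule $Y=L^2(M)$.
The Frobenius--Perron dimension of $Y$ is $[M:N]$.
So the dimensions $d_i$ of the simple summands of $Y^{\otimes k}$, listed with multiplicity, have an integer sum.
For a Galois automorphism $\sigma$ we have $|\sigma(d_i)|\le d_i$ and $\sum\sigma(d_i)=\sum d_i$.
Hence $\sigma(d_i)=d_i$, and $\mathcal{C}$ is integral.

The multiplication matrix of $Y$ is $\Lambda\Lambda^{\mathsf T}$, where $\Lambda$ is the bipartite adjacency matrix of the principal graph.
Thus Lemma~\ref{lem:fusion} applies, and $\tau(Y^{\otimes k})$ counts the closed walks of length $2k$ at the distinguished vertex.
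For a $6$-supertransitive subfactor these counts are the Catalan numbers for $k\le6$.
This contradicts Proposition~\ref{prop:measures}(1).
\end{proof}

\begin{remark}
The subfactor of index $4$ whose principal graph is the affine diagram $\widetilde{E}_8$ is $5$-supertransitive, so Theorem~\ref{thm:subfactor} is sharp.
The extended Haagerup subfactor is $7$-supertransitive, so the hypothesis on the index cannot be omitted.
For both examples see \cite{JMS}.
\end{remark}

\section{Concluding remarks}
\label{sec:remarks}

\noindent
Theorem~\ref{thm:unitary} is best possible as a statement for all $n\ge2$.
We have not recovered the eighth moment theorem of \cite{GT} for large $n$, and the twentieth moment in Theorem~\ref{thm:real} is not optimal.

In the unitary case, a further improvement needs more information than the integrality of $y$.
Indeed, the masses
\[
\tfrac{29}{108},\quad \tfrac58,\quad \tfrac1{18},\quad \tfrac1{20},\quad \tfrac1{1080}
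\qquad\text{at the points}\qquad 0,\ 1,\ 3,\ 4,\ 9
\]
form an arithmetic measure with moments $k!$ for all $k\le5$.

One can also ask for a bound without CFSG under the weaker hypothesis that every orbit of a finite subgroup of $\Or(n)$, $n\ge3$, is a spherical $t$-design.
This hypothesis controls the invariants of the symmetric powers only.
It does not determine the moments of the trace, and our argument does not apply to it.

\end{document}
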